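\documentclass[12pt]{amsart}
\usepackage[textwidth=420pt,marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\HH{\mathbb H}
\newcommand\fg{\mathfrak g}
\newcommand\fk{\mathfrak k}
\newcommand\fp{\mathfrak p}
\newcommand\fa{\mathfrak a}
\newcommand\fu{\mathfrak u}
\newcommand\fm{\mathfrak m}
\newcommand\fC{\mathfrak C}
\newcommand\cN{\mathcal N}
\newcommand\dR{\mathbf R}
\newcommand\quot{/\!\!/}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\res{res}
\DeclareMathOperator\wt{wt}
\DeclareMathOperator\Sym{Sym}
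\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Spec{Spec}

\title[Chevalley restriction for commuting triples]
{Chevalley restriction for commuting triples \\ in split symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen and Ng\^o conjectured a Chevalley restriction theorem for schemes of commuting $d$-tuples in a reductive Lie algebra, and the same question arises for symmetric pairs. For $d \geqslant 3$, the known cases rely on the invariant theory of classical groups. We prove the restriction theorem for commuting triples in every split symmetric pair, including the five exceptional ones.

The proof passes through commuting quadruples, whose equations form an isotropic section of an orthogonal bundle, as in Donaldson-Thomas theory of Calabi-Yau 4-folds. We show that the invariant cohomology of the associated square root complex is the module of alternating polynomials on four copies of a Cartan subspace. Triples are recovered by local cohomology in the fourth variable.

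As an application, we express a four-variable Molien series of any Weyl group as a sum over nilpotent orbits.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Invariants of commuting schemes govern the Hitchin morphism for Higgs bundles on varieties of higher dimension \cite{CN1}. Let $\fg$ be a complex reductive Lie algebra with an involution $\theta$, and let $\fg = \fk \oplus \fp$ be the decomposition into $(\pm 1)$-eigenspaces. Let $K$ be the connected subgroup of the adjoint group corresponding to $\fk$. We compare two schemes:
\begin{itemize}
\item $\fC^d \quot K$, where $\fC^d \subseteq \fp^d$ is the closed subscheme cut out by the equations $[x_a,x_b]=0$ for $1 \leqslant a < b \leqslant d$,
\item $\fa^d / W$, where $\fa \subseteq \fp$ is a Cartan subspace and $W = N_K(\fa)/Z_K(\fa)$.
\end{itemize}

\begin{question} \label{question}
Is the restriction map $\C[\fC^d]^K \to \C[\fa^d]^W$ an isomorphism?
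\end{question}

For $d=1$, this is the theorem of Chevalley and Kostant-Rallis \cite{KR}. For the involution exchanging the two factors of $\fg = \mathfrak h \oplus \mathfrak h$, a positive answer was conjectured by Chen-Ng\^o \cite{CN1}. Nadimpalli-Pattanayak \cite{NaP} took up the question for other symmetric pairs. The main difficulty is to show that $\C[\fC^d]^K$ has no nilpotents. For $d \geqslant 3$, the scheme $\fC^d$ is in general reducible and is not a complete intersection. The existing proofs in this range use generators given by traces of matrices, so they are confined to classical types.

\subsection{Commuting triples}

In this paper, the pair $(\fg,\fk)$ is \emph{split}, i.e.~$\fa$ is a Cartan subalgebra of $\fg$. Such pairs are also said to have maximal rank. Each $\fg$ has exactly one up to conjugation, and $W$ is the Weyl group of $\fg$. We write $r$ for the rank and $N$ for the number of positive roots, so that
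$$
\dim \fk = N, \qquad \dim \fp = N+r.
$$

\begin{theorem} \label{main}
For every split symmetric pair, restriction is an isomorphism
$$
\C[\fC^3]^K \xrightarrow{\ \sim\ } \C[\fa^3]^W.
$$
In particular, $\fC^3 \quot K$ is reduced, normal, and Cohen-Macaulay.
\end{theorem}

This covers the exceptional pairs
$$
(\mathfrak e_6, \mathfrak{sp}_8), \quad (\mathfrak e_7, \mathfrak{sl}_8), \quad (\mathfrak e_8, \mathfrak{so}_{16}), \quad (\mathfrak f_4, \mathfrak{sp}_6 \oplus \mathfrak{sl}_2), \quad (\mathfrak g_2, \mathfrak{sl}_2 \oplus \mathfrak{sl}_2).
$$
As far as we know, Question \ref{question} had been answered for these pairs only when $d \leqslant 2$.

\begin{remark}
Our method needs both $d \leqslant 3$ and splitness. It does not apply to the pairs $(\mathfrak h \oplus \mathfrak h, \mathfrak h)$, so we make no claim about the original conjecture of Chen-Ng\^o.
\end{remark}

\subsection{Square root complex}

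We deduce Theorem \ref{main} from a statement about quadruples. Fix a non-degenerate symmetric form $(\cdot,\cdot)$ on $\fg$, invariant under $\ad \fg$ and $\theta$. Split the six equations of $\fC^4$ into two maps $\fp^4 \to \fk^3$:
$$
\mu := ([x_2,x_3],[x_3,x_1],[x_1,x_2]), \qquad \nu := ([x_1,x_4],[x_2,x_4],[x_3,x_4]).
$$
The Jacobi identity gives $(\mu,\nu)=0$.

\begin{definition} \label{defF}
The \emph{square root complex} is
$$
F = F(\fg) := \C[\fp^4] \otimes \Lambda^\bullet(\fk^3), \qquad \partial := \partial_0 + \partial_1,
$$
where $\partial_0$ is contraction with $\mu$ and $\partial_1$ is exterior multiplication by $\nu$. Then $\partial^2 = (\mu,\nu) = 0$. We give degree $0$ to linear functions of $x_1,x_2,x_3$, degree $2$ to linear functions of $x_4$, and degree $-1$ to the exterior generators. Thus $\partial$ has degree $1$.
\end{definition}

The group $K$ acts trivially on $\Lambda^{3N}(\fk^3)$, and we fix a generator of this line. Taking its coefficient and restricting to $\fa^4$ defines a map $\res : F \to \C[\fa^4]$. It kills coboundaries, because $\mu$ and $\nu$ vanish on $\fa^4$. Let $\delta \in \C[\fa]$ be the product of the positive roots and put
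$$
M = M(\fg) := \big(\delta(x_4)\, \C[\fa^4]\big)^W.
$$
Division by $\delta(x_4)$ identifies $M$ with the module of $W$-alternating polynomials on $\fa^4$.

\begin{theorem} \label{purity}
For every split symmetric pair, $\res$ induces an isomorphism
$$
H^\bullet(F)^K \xrightarrow{\ \sim\ } M.
$$
\end{theorem}

Here is the idea of the proof. We filter the local cohomology of $F^K$ along the locus where $x_4$ is nilpotent by the orbit of $x_4$. The zero orbit contributes $\C[\fC^3]^K$ in the top degree, and every other orbit contributes at least four degrees lower. Since $F$ is self-dual, this upper bound gives a lower bound on the degrees of $H^\bullet(F)^K$. By induction on the rank, Theorem \ref{purity} can only fail where $x_4$ is nilpotent, and the two bounds together rule this out.

\subsection{Application: a sum over nilpotent orbits}

Superscripts denote centralizers. Complete a nilpotent $e \in \fp$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h \in \fk$ and $f \in \fp$, taking $h=f=0$ when $e=0$. Let $C_e \subseteq K$ be the centralizer of the triple, which is reductive. Let $\fu_e \subseteq \fk^e$ be the sum of the positive eigenspaces of $\ad h$. Define
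\begin{equation} \label{defDelta}
\Delta(e) := \tr\big(1 + \ad h \,\big|\, \fp^e\big) - \dim \fp.
\end{equation}
We show in Proposition \ref{ineq} that $\Delta(e) \geqslant 1$ for $e \neq 0$.

\begin{theorem} \label{identity}
Let $q := t_1t_2t_3$, and write $\gamma := g\, q^{(\ad h)/2}$ for $g \in C_e$. Then
\begin{multline*}
\sum_{e} q^{2\Delta(e)} \int \det\nolimits_{\fp^e}(g)^4 \,
\frac{\det_{\fu_e}(1-\gamma) \prod_{1 \leqslant a<b \leqslant 3} \det_{\fk^e}(1-t_at_b\gamma)}{\det_{\fp^e}(1-q\gamma) \prod_{a=1}^3 \det_{\fp^e}(1-t_a\gamma)} \, dg \\
= \frac{1}{|W|} \sum_{w \in W} \frac{1}{\det_\fa(1-qw) \prod_{a=1}^3 \det_\fa(1-t_aw)}
\end{multline*}
as formal power series. Here $e$ runs over representatives of the nilpotent $K$-orbits in $\fp$, and $dg$ is the Haar probability measure on a maximal compact subgroup of $C_e$.
\end{theorem}

Modulo $q^2$, only $e=0$ contributes, and we obtain a constant term identity for $K$. For $\fg = \mathfrak{sl}_2$, there are three orbits and the theorem reads
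$$
\prod_{a<b}(1-t_at_b) \sum_{k \geqslant 0} \mathsf{h}_k^2 + \frac{2q^2}{(1-q^2)\prod_a (1-qt_a)} = \sum_{k \geqslant 0} \mathsf{h}_{2k},
$$
where $\mathsf h_k$ is the complete symmetric polynomial of degree $k$ in $t_1,t_2,t_3,q$.

\subsection{Relations with other works}

The conjecture of Chen-Ng\^o was proved for general linear groups by Vaccarino \cite{Vac} and Domokos \cite{Dom}, and for symplectic groups in \cite{CN2}. Orthogonal groups are the subject of \cite{SXX}. Li-Nadler-Yun \cite{LNY} proved the case $d=2$ for all reductive groups. Question \ref{question} is treated in \cite{NaP} for several families of classical pairs and all $d$, so Theorem \ref{main} overlaps with that paper in classical types. For split pairs, the case $d=2$ goes back to Panyushev \cite{Pan}, who showed that $\fC^2$ is a normal complete intersection. Tevelev \cite{Tev} proved surjectivity for $d=2$ and all symmetric pairs, and he remarks that his argument extends to more summands. See also \cite{BLLT}. We use none of these results.

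The complex $F$ is an instance of a construction of Polishchuk-Vaintrob \cite{PV} for isotropic sections. It plays the role of the virtual structure sheaf of Oh-Thomas \cite{OT} on the stack $[\fC^4/K]$. Square roots which single out the fourth direction appear in Nekrasov-Piazzalunga \cite{NP}, and Cao-Kool-Monavari \cite{CKM} use such a choice to pass from 4-folds to 3-folds. Placing $x_4$ in degree $2$ and imposing nilpotent support is familiar from the singular support theory of Arinkin-Gaitsgory \cite{AG}. For $\fg = \mathfrak{gl}_n$, the integrand of the term $e=0$ in Theorem \ref{identity} is, up to a monomial, that of the index of D0-branes on an O8-plane \cite{HKKP}.

The proof has two main external inputs: a Cohen-Macaulay criterion of Van den Bergh \cite{VdB} (Theorem \ref{VdB}), and a trace inequality of Serre \cite{Ser}. We prove the case of Serre's inequality that we need in Appendix \ref{appSerre}. This is the only place where the classification of root systems enters.

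\section{Square root formalism}

The centre $\mathfrak z$ of $\fg$ lies in $\fa$. Passing from $[\fg,\fg]$ to $\fg$ tensors $F$ and $M$ with $\C[\mathfrak z^4]$, and similarly affects both sides of Theorems \ref{main} and \ref{identity} in the same way. From now on we therefore assume that $\fg$ is semisimple and non-zero.

\subsection{Split pairs} \label{secKR}

We use the following standard facts \cite{KR}.
\begin{itemize}
\item Cartan subspaces are conjugate under $K$, and semisimple elements of $\fp$ have closed orbits. Restriction identifies $P := \C[\fp]^K$ with $\C[\fa]^W = \C[p_1,\ldots,p_r]$, where the $p_i$ are homogeneous.
\item The zero set of $P_+ := (p_1,\ldots,p_r)$ is the cone $\cN$ of nilpotent elements of $\fp$. It is a finite union of $K$-orbits, each stable under scaling.
\item For $e \in \cN$, the eigenvalues of $\ad h$ on $\fg^e$ are non-negative. The group $K^e$ is the semidirect product of $C_e$ and a unipotent group with Lie algebra $\fu_e$.
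\item For any symmetric pair, split or not, $\dim \fp - \dim \fk \leqslant \dim \fa$.
\end{itemize}
We always let $\C[\fp]$ and $P$ act on $F$ and $M$ through the variable $x_4$.

\subsection{Two inequalities}

Let $\lambda \in \fk$ be semisimple with real eigenvalues. For a representation $V$ of $K$, denote the eigenspaces of $\lambda$ by $V_j$ and put
$$
|V|_\lambda := \sum_{j > 0} j \dim V_j.
$$
Inequalities like the first one below are studied by Benoist-Kobayashi \cite{BK} in connection with temperedness.

\begin{proposition} \label{ineq}
\begin{enumerate}
\item If $\lambda \neq 0$, then $|\fp|_\lambda > |\fk|_\lambda$.
\item If $e \in \cN$ is non-zero, then $\Delta(e) \geqslant 1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $m_j := \dim \fp_j - \dim \fk_j$. Then $m_j = m_{-j}$ and $\sum_j m_j = r$. For $\tau \in \R$, consider
$$
\psi(\tau) := r + \tr_\fg\big(\theta \exp(i\tau \ad \lambda)\big) = \sum_j m_j (1-\cos j\tau).
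$$
By Proposition \ref{Serre}, $\psi \geqslant 0$. A Cartan subspace of the pair $(\fg^\lambda,\fk^\lambda)$ spans a toral subalgebra together with $\lambda$, so it has dimension at most $r-1$. Hence $m_0 \leqslant r-1$. The mean value $r-m_0$ of $\psi$ is therefore positive, and $\psi$ is not identically zero. Part (1) follows from
$$
\int_0^\infty \frac{\psi(\tau)}{\tau^2} \, d\tau = \frac{\pi}{2} \sum_j m_j |j| = \pi \big(|\fp|_\lambda - |\fk|_\lambda\big).
$$

For (2), take $\lambda = h$. For $j \geqslant 0$, we have $\dim \fp^e_j = \dim \fp_j - \dim \fk_{j+2}$. Substituting this and $\dim \fp = \dim \fp_0 + 2\sum_{j \geqslant 1} \dim \fp_j$ into \eqref{defDelta} gives
$$
\Delta(e) = \sum_{j \geqslant 2} (j-1)\, m_j.
$$
For odd $j>0$, the map $(\ad e)^j : \fp_{-j} \to \fk_j$ is an isomorphism, so $m_j=0$. Thus $\psi(\tau) = 4\sum_{k \geqslant 1} m_{2k} \sin^2 k\tau$. Since $\int_0^\pi \sin^2 k\tau \, \cot^2\tau \, d\tau = \frac{\pi}{2}(2k-1)$, the integer $\Delta(e)$ equals
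\[
\frac{1}{2\pi} \int_0^\pi \psi(\tau) \cot^2\tau \, d\tau > 0. \qedhere
\]
\end{proof}

\subsection{Restriction to Levi subalgebras} \label{secLevi}

\begin{remark} \label{filt}
We will meet several complexes $E$ with differential $\partial_0+\partial_1$ and a bounded exterior degree $k$, which is lowered by $\partial_0$ and raised by $\partial_1$, each time by one. The quantity $\deg - k$ is preserved by $\partial_1$ and raised by $\partial_0$. It defines a filtration which is finite in each degree. Hence there is a convergent spectral sequence from $H^\bullet(E,\partial_1)$ to $H^\bullet(E)$.
\end{remark}

Let $y \in \fa$. Then $(\fg^y,\fk^y)$ is a split pair with Cartan subspace $\fa$ and Weyl group $W^y$. Write $\fk = \fk^y \oplus \fk'$ and $\fp = \fp^y \oplus \fp'$ for the orthogonal decompositions. Define a $K^y$-equivariant map
$$
\pi_y : F \otimes_{\C[\fp]} \C[\fp^y] \longrightarrow F(\fg^y) \otimes (\det \fk')^{\otimes 3}
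$$
by restricting $x_1,x_2,x_3$ to $\fp^y$ and projecting $\Lambda^\bullet(\fk'^{\,3})$ to its top degree. On $(\fp^y)^4$, both $\mu$ and $\nu$ take values in $(\fk^y)^3$. So $\pi_y$ commutes with $\partial_0$ and with $\partial_1$. The map $\res$ for $\fg$ is the composition of $\pi_y$ and the map $\res$ for $\fg^y$.

\begin{lemma} \label{image}
The map $\res$ sends $H^\bullet(F)^K$ into $M$.
\end{lemma}

\begin{proof}
Let $c$ be a $K$-invariant cocycle. Then $\res(c)$ is $W$-invariant. Suppose that $\delta(y)=0$. Specializing $\pi_y(c)$ to $x_4=y$ gives a cocycle in a complex where $\partial_1=0$, because $y$ is central in $\fg^y$. Its component of top exterior degree is therefore killed by $\partial_0$. Since $\fg^y$ is not abelian, $\mu$ is non-zero on $(\fp^y)^3$, so this component vanishes. Hence $\res(c)$ vanishes on $\fa^3 \times \{y\}$. It follows that $\delta(x_4)$ divides $\res(c)$.
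\end{proof}

Let $\fp^y_\circ \subseteq \fp^y$ be the locus of $x_4$ for which $\ad x_4$ is invertible on $\fk' \oplus \fp'$. It contains $y$, and it is the non-vanishing locus of a homogeneous $K^y$-invariant polynomial.

\begin{lemma} \label{qis}
Over $\fp^y_\circ$, the map $\pi_y$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
By Remark \ref{filt}, it suffices to prove this for the differential $\partial_1$. For $x_4 \in \fp^y_\circ$, the map $\ad x_4$ sends $\fp^y$ to $\fk^y$, and it sends $\fp'$ isomorphically to $\fk'$. So the source is the tensor product over $\C[\fp^y_\circ]$ of $(F(\fg^y),\partial_1)$ and the Koszul cochain complex of a system of linear coordinates on $\fp'^{\,3}$. The latter is a free resolution of the constants in its top exterior degree, and $\pi_y$ is induced by the augmentation.
\end{proof}

\section{Local cohomology} \label{secloc}

Let $E$ be a differential graded module over an evenly graded ring $A$ with zero differential. For a homogeneous ideal $I$, let $\check C_I$ be the extended \v{C}ech complex on finitely many homogeneous generators. We write $\HH_I^\bullet(E)$ for the cohomology of the total complex of $\check C_I \otimes_A E$. There is a spectral sequence with finitely many columns
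\begin{equation} \label{ss}
E_2^{j,i} = H^j_I\big(H^\bullet(E)\big)_i \ \Longrightarrow \ \HH_I^{i+j}(E).
\end{equation}

\subsection{Contribution of an orbit}

For a graded $K$-equivariant $\C[\fp]$-module $L$, put
$$
\Phi(L) := (L \otimes_{\C[\fp]} F)^K.
$$
This is an exact functor to complexes of $\C[\fp^3]^K$-modules, and it commutes with direct limits. By totalization, it extends to the bounded derived category. For a locally closed union of orbits $Z \subseteq \cN$, let $\dR\Gamma_Z$ be the local cohomology complex of $\mathcal O_\fp$ with supports in $Z$. Then $\HH^\bullet_{P_+}(F^K)$ is the cohomology of $\Phi(\dR\Gamma_\cN)$. This complex is an iterated extension of the complexes $\Phi(\dR\Gamma_O)$, where $O$ runs over the orbits in $\cN$.

\begin{proposition} \label{orbit}
Let $O = K \cdot e \subseteq \cN$. The cohomology of $\Phi(\dR\Gamma_O)$ vanishes in degrees greater than $-\dim \fp - 4\Delta(e)$.
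\end{proposition}

\begin{proof}
Denote the eigenvalue of $h$ by $\wt$, and call $\deg + \wt$ the \emph{twisted degree}. On $K$-invariants, it agrees with $\deg$. The maximal ideal of $e$ in $\C[\fp]$ is homogeneous for the twisted degree, because $[h,e]=2e$. So the twisted degree passes to fibres at $e$.

Let $V := \fp/[\fk,e]$ be the normal space to $O$ at $e$, and let $c := \dim V$. As $K^e$-modules with an action of $h$, we have
\begin{equation} \label{duals}
V \cong (\fp^e)^*, \qquad \fk/[e,\fp] \cong (\fk^e)^*.
\end{equation}
Since $O$ is smooth, its only local cohomology sheaf is in degree $c$. The annihilators of the powers of the ideal of $O$ form an exhaustive increasing filtration of this sheaf. Its quotients are the equivariant vector bundles on $O$ with fibres $\det V \otimes \Sym^m V$, for $m \geqslant 0$. The $m$-th quotient contributes to $\Phi(\dR\Gamma_O)$ the complex
$$
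\dR\Gamma\big(K^e, \det V \otimes \Sym^m V \otimes F|_{x_4=e}\big)[-c].
$$
The cohomology of $K^e$ is computed by the Chevalley-Eilenberg complex $(\Lambda^\bullet \fu_e^* \otimes -)^{C_e}$.

On $F|_{x_4=e}$, the differential $\partial_1$ is exterior multiplication by a linear map $\fp^3 \to \fk^3$, with kernel $(\fp^e)^3$ and image $[e,\fp]^3$. Therefore
$$
H^\bullet(F|_{x_4=e},\partial_1) \cong \C[(\fp^e)^3] \otimes (\det [e,\fp])^{\otimes 3} \otimes \Lambda^\bullet\big((\fk/[e,\fp])^3\big).
$$
Together with Remark \ref{filt}, this shows that the cohomology of $\Phi(\dR\Gamma_O)$ is obtained by a succession of convergent spectral sequences from the $C_e$-invariants of
\begin{multline} \label{Ee}
\det V[-c] \otimes (\det [e,\fp])^{\otimes 3} \\
\otimes \Lambda^\bullet \fu_e^* \otimes \Sym^\bullet V \otimes \C[(\fp^e)^3] \otimes \Lambda^\bullet\big((\fk/[e,\fp])^3\big).
\end{multline}

By \eqref{duals}, each generator of the four algebras in the second line is dual to a vector of $\fg^e$. Let $j \geqslant 0$ be the weight of this vector, so $j \geqslant 1$ in the case of $\fu_e$. The total degrees of the generators are, respectively,
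$$
1-j, \qquad -2-j, \qquad -j, \qquad -1-j.
$$
None is positive. So the top degree of \eqref{Ee} is the degree of its first line.

Put $n_e := \tr(1+\ad h \,|\, \fp^e) = \dim \fp + \Delta(e)$. The line $\det V[-c]$ has degree $-n_e$. If $v \in \fp$ has weight $j$, then the exterior generator $[e,v]$ has twisted degree $j+1$. Since $\ad h$ is traceless on $\fp$, the line $\det[e,\fp]$ has degree
$$
\tr(1+\ad h \,|\, \fp/\fp^e) = \dim \fp - n_e.
$$
The total is $3\dim \fp - 4n_e = -\dim \fp - 4\Delta(e)$.
\end{proof}

\subsection{Dimensional reduction to triples}

\begin{proposition} \label{upper}
We have $\HH^i_{P_+}(F^K) = 0$ for $i > -N-r$. Moreover, there is an isomorphism of $\C[\fp^3]^K$-modules
$$
\HH^{-N-r}_{P_+}(F^K) \cong \C[\fC^3]^K.
$$
\end{proposition}

\begin{proof}
By Propositions \ref{ineq} and \ref{orbit}, the non-zero orbits contribute only in degrees at most $-N-r-4$. So we may replace $\cN$ by $\{0\}$. We have
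$$
\Phi(\dR\Gamma_{\{0\}}) = \big(\det \fp \otimes \Sym^\bullet \fp \otimes \C[\fp^3] \otimes \Lambda^\bullet(\fk^3)\big)^K[-\dim \fp],
$$
where $\fp$ has degree $-2$ in the first two factors. The group $K$ acts trivially on $\det \fp$. The top degree is $-\dim \fp = -N-r$, and the last differential is
$$
\partial_0 : (\C[\fp^3] \otimes \fk^3)^K \longrightarrow \C[\fp^3]^K.
$$
Since $K$ is reductive, its cokernel is $\C[\fC^3]^K$.
\end{proof}

\subsection{Duality}

We use the following result \cite{VdB}, in the form given in \cite[Sect.~4.4]{SV}. We only state it for self-dual representations, where sign conventions play no role.

\begin{theorem}[Van den Bergh] \label{VdB}
Let $Y$ and $U$ be self-dual representations of a connected reductive group $K$. Assume that $Y$ has a closed orbit with finite stabilizer. Let $\beta_i$ be the weights of $Y$, listed with multiplicity, and let $2\rho$ be the sum of the positive roots of $K$. Suppose that every highest weight $\chi$ of $U$ satisfies
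$$
\chi + 2\rho \in \Sigma := \Big\{ \sum_i a_i \beta_i \ : \ -1 < a_i \leqslant 0 \Big\}.
$$
Then $(\C[Y] \otimes U)^K$ is a Cohen-Macaulay $\C[Y]^K$-module.
\end{theorem}

Put $A := \C[\fp^4]^K$, and let $\fm \subseteq A$ be the ideal of the origin.

\begin{proposition} \label{duality}
The space $\HH^i_\fm(F^K)$ is the graded dual, with respect to polynomial degree, of $H^{2r-2N-i}(F)^K$.
\end{proposition}

\begin{proof}
The tuples in $\fp^4$ with no regular semisimple entry form a subset of codimension $4$. A tuple with a regular semisimple entry has a closed orbit, and its stabilizer lies in the finite stabilizer of that entry. The group $K$ acts faithfully on $\fp$, since $[\fp,\fp]=\fk$. So a non-trivial element of this finite group imposes at least three conditions on the other entries. Hence, outside a subset of codimension at least $3$, orbits are closed and stabilizers are trivial.

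It follows that $n := \dim A = 3N+4r$, and that
$$
\Hom_A(F^K,A) = \Hom_{\C[\fp^4]}(F,\C[\fp^4])^K.
$$
It also follows that $\omega_A$ is free, generated by the contraction of the volume form of $\fp^4$ with $\det \fk$. See \cite{Kno} and \cite[Sect.~4.1]{SV} for both statements. This generator has degree $2(N+r)$.

Next, we apply Theorem \ref{VdB} to $Y = \fp^4$ and $U = \Lambda^\bullet(\fk^3)$. The maximum of a real coweight $\lambda \neq 0$ on the closure $\overline \Sigma$ is $4|\fp|_\lambda$. For any weight $\chi$ of $U$, Proposition \ref{ineq} gives
$$
\langle \chi + 2\rho, \lambda \rangle \leqslant 3|\fk|_\lambda + |\fk|_\lambda < 4|\fp|_\lambda.
$$
So $\chi+2\rho$ lies in $(1-\epsilon)\overline\Sigma \subseteq \Sigma$ for some $\epsilon>0$. Thus the torsion-free $A$-module $F^K$ is maximal Cohen-Macaulay. By local duality, $\check C_\fm \otimes F^K$ is quasi-isomorphic to the graded dual of $\Hom_A(F^K,\omega_A)$, shifted up by $n$.

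Finally, for $u$ of exterior degree $k$, let $\langle u,v \rangle$ be the top coefficient of $(-1)^{k(k-1)/2} u \wedge v$. This is a perfect $K$-invariant pairing on $F$, for which $\partial_0$ and $\partial_1$ are self-adjoint. It identifies $F^K$ with $\Hom_A(F^K,\omega_A)$, raising degrees by $3N+2(N+r)$. So $H^l(F)^K$ is dual to local cohomology in degree $n - (l+5N+2r) = 2r-2N-l$.
\end{proof}

\begin{proposition} \label{lower}
We have $H^i(F)^K = 0$ for $i < -N$.
\end{proposition}

\begin{proof}
Each coordinate of $\mu$ or $\nu$ is the anticommutator of $\partial$ with exterior multiplication or contraction by a constant vector. So $H^\bullet(F)^K$ is a module over $\C[\fC^4]^K$.

Let $J \subseteq A$ be generated by the $4r$ functions $p_i(x_a)$. We claim that $J$ vanishes only at the origin of $\fC^4 \quot K$. Consider a commuting tuple of nilpotent elements with an entry $e \neq 0$. All entries lie in $\fp^e$. So the tuple has a limit under the one-parameter subgroup generated by $h$, in which that entry is zero. Its orbit is therefore not closed, and this proves the claim.

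By \eqref{ss}, we get $\HH^\bullet_\fm(F^K) = \HH^\bullet_J(F^K)$. The complex $\check C_J$ is the tensor product of $\check C_{P_+}$ and the \v{C}ech complex on $3r$ elements of degree zero. By Proposition \ref{upper}, $\HH^i_\fm(F^K)$ vanishes for $i > -N+2r$. Now apply Proposition \ref{duality}.
\end{proof}

\section{Cohomology of the square root complex}

\subsection{Induction on the rank}

We place an element of $M$ of polynomial degree $m$ in $x_4$ in degree $2m-3N$. Then $\res$ preserves degrees, and $M$ lies in degrees at least $-N$. The only local cohomology of $\C[\fa]$ at the origin is $\det \fa \otimes \Sym^\bullet \fa$, in cohomological degree $r$. Both $\delta$ and $\det \fa$ transform by the sign character of $W$. Therefore $H^j_{P_+}(M)=0$ for $j \neq r$, and
\begin{equation} \label{locM}
H^r_{P_+}(M) = \C\delta \otimes \det \fa \otimes \big(\C[\fa^3] \otimes \Sym^\bullet \fa\big)^W.
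\end{equation}
The summand with $\Sym^m \fa$ has total degree $-N-r-2m$, where we include the cohomological degree $r$.

\begin{proof}[Proof of Theorem \ref{purity}]
The statement is trivial for abelian Lie algebras. By induction on the semisimple rank, we may assume it for $\fg^y$, for all non-zero $y \in \fa$. Put $H := H^\bullet(F)^K$. Let $T_0$ and $T_1$ be the kernel and cokernel of the map $\res : H \to M$ of Lemma \ref{image}.

We first show that $T_0$ and $T_1$ are $P_+$-torsion. Fix a non-zero $y \in \fa$. Since Cartan subspaces of $\fp^y$ are conjugate, $K^y$ is generated by its identity component $K^y_0$ and by $N_{K^y}(\fa)$. The latter acts on $\fa$ through $W^y$. By Luna's slice theorem \cite{Lun}, there is an open neighbourhood $U \subseteq \fp^y_\circ$ of $y$, defined by the non-vanishing of a $K^y$-invariant function, such that $P_U := \C[U]^{K^y}$ is \'etale over $P$ and
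$$
K \times_{K^y} U \cong \fp \times_{\Spec P} \Spec P_U.
$$
With Lemma \ref{qis}, this gives
$$
H \otimes_P P_U \cong \Big( H^\bullet(F(\fg^y)) \otimes (\det \fk')^{\otimes 3} \Big)^{K^y} \otimes_{\C[\fa]^{W^y}} P_U.
$$
The connected group $K^y_0$ acts orthogonally on $\fk'$, hence trivially on $\det \fk'$. By induction, $\res$ identifies the $K^y_0$-invariants of the bracket with $M(\fg^y) \otimes (\det \fk)^{\otimes 3}$. This identification is equivariant for $N_{K^y}(\fa)$, which acts trivially on the target. So $K^y_0$-invariants and $K^y$-invariants agree, and
$$
H \otimes_P P_U \cong M(\fg^y) \otimes_{\C[\fa]^{W^y}} P_U \cong M \otimes_P P_U.
$$
The last isomorphism holds because the roots which do not vanish at $y$ are invertible on $U \cap \fa$, so that all stabilizers in $W$ of points of $U \cap \fa$ lie in $W^y$. The composite is $\res \otimes P_U$. As $y$ varies, the schemes $\Spec P_U$ cover the complement of the origin in $\Spec P$. Hence $T_0$ and $T_1$ are $P_+$-torsion.

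Since $M$ is torsion-free, we obtain $H^0_{P_+}(H) = T_0$, an exact sequence
$$
0 \to T_1 \to H^1_{P_+}(H) \to H^1_{P_+}(M) \to 0,
$$
and $H^j_{P_+}(H) = H^j_{P_+}(M)$ for $j \geqslant 2$. Both $T_0$ and $T_1$ lie in degrees at least $-N$. For $T_0$ this is Proposition \ref{lower}, and $T_1$ is a quotient of $M$.

Now consider the spectral sequence \eqref{ss} for $F^K$ and $P_+$. By \eqref{locM}, the part of the $E_2$-page of total degree greater than $-N-r$ consists exactly of $T_0$ in column $0$ and $T_1$ in column $1$. Differentials raise the column by at least two and the total degree by one. So no non-zero differential enters or leaves this part. By Proposition \ref{upper}, the abutment vanishes in these degrees. We conclude that $T_0 = T_1 = 0$.
\end{proof}

In particular, the spectral sequence has a single non-zero column, and
\begin{equation} \label{collapse}
\HH^\bullet_{P_+}(F^K) \cong H^r_{P_+}(M)[-r]
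\end{equation}
as graded $\C[\fp^3]^K$-modules.

\subsection{Restriction theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Take the part of degree $-N-r$ in \eqref{collapse}. By Proposition \ref{upper} and \eqref{locM}, we obtain an isomorphism of $\C[\fp^3]^K$-modules
$$
\varphi : \C[\fC^3]^K \longrightarrow \C[\fa^3]^W.
$$
The source is a quotient of $\C[\fp^3]^K$, which acts on the target by restriction. Hence $\varphi(u) = u|_{\fa^3} \cdot \varphi(1)$ for all $u$. Since $\varphi$ is surjective, $\varphi(1)$ is a unit. So restriction is an isomorphism.
\end{proof}

\subsection{Euler characteristics}

\begin{proof}[Proof of Theorem \ref{identity}]
Give the character $t_a$ to linear functions of $x_a$ for $a \leqslant 3$, the character $q^{-1}$ to linear functions of $x_4$, and the character $q/t_a$ to the $a$-th copy of $\fk$. This torus action commutes with $\partial$ and with all constructions of Section \ref{secloc}. We compute the equivariant Euler characteristic of $\HH^\bullet_{P_+}(F^K)$ in two ways.

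The lines $\Lambda^{3N}(\fk^3)$, $\C\delta$, and $\det \fa$ have characters $q^{2N}$, $q^{-N}$, and $q^r$. By \eqref{locM} and \eqref{collapse}, the Euler characteristic is $(-q)^{\dim \fp}$ times the right-hand side of the theorem.

It is also the sum over $e$ of the Euler characteristics of the $C_e$-invariants of \eqref{Ee}. Here we multiply characters by $q^{-\wt/2}$, so that the torus fixes $e$. All polynomial generators in \eqref{Ee} then have positive degree in $t_1,t_2,t_3$, so each character occurs with finite multiplicity. Since $\exp(\pi i \ad h) \in C_e$, invariants have even weight. So the twist does not affect signs.

Take the trace of $g^{-1} \in C_e$. By \eqref{duals}, the second line of \eqref{Ee} gives the fraction in the theorem. The line $\det V[-c]$ gives $(-q)^c \det_{\fp^e}(\gamma)$. The isomorphism $\ad e : \fp/\fp^e \to [e,\fp]$ raises weights by two, and $\det(\fp/\fp^e) \cong \det(\fp^e)^*$. So the line $(\det[e,\fp])^{\otimes 3}$ gives
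$$
\prod_{a=1}^3 \big(-t_a^{-1}\big)^{\dim \fp - c} \det\nolimits_{\fp^e}(\gamma) = (-q)^{c-\dim \fp} \det\nolimits_{\fp^e}(\gamma)^3.
$$
By \eqref{defDelta}, the product of these two factors is $(-q)^{\dim \fp} \, q^{2\Delta(e)} \det_{\fp^e}(g)^4$. Averaging over $g$ and summing over $e$ gives $(-q)^{\dim \fp}$ times the left-hand side.
\end{proof}

\appendix

\section{Serre's trace inequality} \label{appSerre}

The following is a special case of a theorem stated by Serre in \cite{Ser}.

\begin{proposition} \label{Serre}
Let $\lambda \in \fk$ be semisimple with real eigenvalues. Then the automorphism $\sigma := \theta \exp(i \ad \lambda)$ satisfies $\tr_\fg \sigma \geqslant -r$.
\end{proposition}

\begin{proof}
We may assume that $\fg$ is simple, with root system $R$. If $\theta$ is outer, then $\fg$ has type $A_n$, $D_{2n+1}$, or $E_6$. So it is the derived algebra of a standard Levi subalgebra in a Lie algebra of type $D_{2m}$ or $E_7$, whose split involution is inner and restricts to $\theta$. The extension of $\sigma$ exchanges the two opposite nilradicals and acts by $-1$ on the centre of the Levi subalgebra. Hence $r + \tr \sigma$ is the same for both Lie algebras.

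We may therefore assume that $\sigma$ is inner. It is then conjugate to an element $t$ of a compact maximal torus, and $\tr \sigma = r + \phi(t)$, where $\phi(t) := \sum_{\alpha \in R} \alpha(t)$. We show that $\phi + 2r \geqslant 0$ on this torus.

\smallskip
\emph{Simply laced types.} Normalize $(\alpha,\alpha)=2$, and let $\kappa$ be the Coxeter number. There are $r\kappa$ roots, and each is an ordered sum of two roots in $2\kappa-4$ ways. Let $t$ be a minimum of $\phi$, so that $\sum_\alpha \alpha(t)\, \alpha = 0$. The real symmetric operator $B := \sum_\alpha \alpha(t)\, (\alpha,\cdot)\, \alpha$ has trace $2\phi$, and
\begin{align*}
\tr B^2 &= \sum_{\alpha,\beta} \big( (\alpha,\beta)^2 - (\alpha,\beta) \big) \, \alpha(t)\beta(t) \\
&= 2\sum_\alpha \alpha(t)^2 + 2(2\kappa-4)\phi + 6r\kappa \ \leqslant \ 8r\kappa + (4\kappa-8)\phi.
\end{align*}
Now $(\tr B)^2 \leqslant r \tr B^2$ gives $(\phi - r\kappa)(\phi+2r) \leqslant 0$, so $\phi \geqslant -2r$.

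\smallskip
\emph{Types $B_r$ and $C_r$.} Let $c_1,\ldots,c_r$ be the cosines of the standard coordinates, and put $m := \sum_i c_i$. In type $C_r$, we have $\phi + 2r = 2\sum_i c_i^2 + 2m^2$. In type $B_r$, the function $\phi = 2m + 4\sum_{i<j} c_ic_j$ is affine in each $c_i$. So we may take all $c_i = \pm 1$. Then $m$ is an integer and $\phi + 2r = 2m(m+1) \geqslant 0$.

\smallskip
\emph{Type $G_2$.} Let $z$ be the trace of $t$ in the standard representation of the long root subgroup $\mathrm{SU}(3)$. Then $\phi + 4 = |z+1|^2$.

\smallskip
\emph{Type $F_4$.} Write the roots as $\pm 2\epsilon_i$, $\pm \epsilon_i \pm \epsilon_j$, and $\pm\epsilon_1 \pm\epsilon_2 \pm\epsilon_3 \pm\epsilon_4$. With $a_i := 2\cos \epsilon_i \in [-2,2]$, we have
$$
\phi + 8 = \tfrac12 \sum_i a_i^2 + \tfrac12 \Big(\sum_i a_i\Big)^2 + a_1a_2a_3a_4.
$$
Only the case $a_1a_2a_3a_4<0$ needs an argument. By symmetry, we may assume that $a_1,a_2,a_3>0$ and $a_4 = -b<0$. Let $u$ be the mean of $a_1,a_2,a_3$. Then
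$$
\phi + 8 \geqslant 6u^2 - 3ub + b^2 - u^3b.
$$
If $b \leqslant u$, then $u^2 \leqslant 4$ bounds this below by $(u-b)(6u-b) \geqslant 0$. If $b \geqslant u$, then $b \leqslant 4/b$ bounds it below by $(b-u)(b^2-2ub+4u^2)/b \geqslant 0$.
\end{proof}

\end{document}
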